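\documentclass{amsbook}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\ch}{ch}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_{p}}

\begin{document}
\frontmatter

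\title{Points on Smooth Non-commutative Surfaces and Artin's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Non-commutative surface, Fat point module, Artin's conjecture}

\begin{abstract}
Artin has conjectured a classification of the function fields of non-commutative projective surfaces. Over the algebraic closure of a finite field, it predicts that each of them is finite over its centre. We prove this for every smooth surface whose canonical class is not numerically trivial. In characteristic zero, we prove the conjecture for smooth surfaces with trivial canonical bimodule, by showing that their function fields are also finite over their centres.

Both results rest on a construction of points. We show, over any algebraically closed field, that a smooth surface whose canonical class has non-zero degree has infinitely many fat points of the same multiplicity. The surfaces are given by homological axioms. No normal element, commutative curve or commutative degeneration is assumed.
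\end{abstract}

\maketitle
\tableofcontents
\mainmatter

\chapter{Introduction}

The non-commutative surfaces which are well understood have been studied through their points. This method depends on a fact which has been observed in examples but not explained: the surfaces one meets always contain a commutative curve. We prove that such a curve must exist on a large class of smooth surfaces, and we use it to settle cases of Artin's conjecture.

\section{Points and the classification problem}

Let $k$ be an algebraically closed field. Let $A$ be a noetherian connected graded $k$-domain of Gelfand--Kirillov dimension three, generated in degree one. Following \cite{AZ1}, the surface $X=\operatorname{Proj}A$ is given by the category $\coh X$ of finitely generated graded right $A$-modules modulo finite dimensional ones. Its {\bf function field} $D$ is the degree zero part of the graded quotient ring of $A$.

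\begin{definition}
A {\bf point} of $X$ of {\bf multiplicity} $\mu$ is a simple object of $\coh X$ represented by a module $M$ with $\dim_{k}M_{n}=\mu$ for $n\gg0$.
\end{definition}

Thus points are the tails of point modules and of fat point modules. The central problem of the subject is the following.

\begin{conjecture}[Artin, {\cite[Conjecture 4.1]{Art}}]
For well behaved $A$, the division ring $D$ is finite over its centre, or is the function field of a Sklyanin algebra, or is the quotient ring of an Ore extension of the function field of a curve.
\end{conjecture}

Over $\Fbar$ all the division rings on this list are finite over their centres. So for this field the conjecture says that $D$ is finite over its centre.

Artin, Tate and Van den Bergh found the points of quantum planes from their defining relations \cite{ATV1}. They proved that such a plane is finite over its centre when the automorphism of its point scheme has finite order \cite{ATV2}. Nyman \cite{Nym} constructed the schemes of truncated point modules of non-commutative projectivizations, with quantum ruled surfaces as the intended application. Rains \cite{Rai} showed that ruled surfaces and their blowups are maximal orders when a certain automorphism has finite order. Bell \cite{Bel} proved that filtered deformations of two-dimensional commutative domains in characteristic $p$ satisfy a polynomial identity.

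Each of these results starts from an explicit construction or from a given curve. Stafford \cite[Section 4]{Sta} notes that every known surface contains a commutative curve, after minor modifications, and that the theory of blowing up relies on it. For abstract surfaces, Chan \cite{Cha} showed, roughly, that a two-dimensional family of points forces $D$ to be finite over its centre, and Chan and Nyman \cite{CN} constructed Mori contractions from suitable rational curves. We know of no earlier theorem which produces a point on an abstract surface.

\section{Smooth surfaces}

Write $\OO$ for the image of $A$ in $\coh X$ and $H^{i}(M)=\Ext^{i}(\OO,M)$. The {\bf Euler form} is $\chi(M,N)=\sum_{i}(-1)^{i}\dim\Ext^{i}(M,N)$.

\begin{definition}\label{def.smooth}
$X$ is a {\bf smooth surface} if the following conditions hold, over $k$ and over each algebraically closed extension of $k$.
\begin{enumerate}
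\item $A$ is strongly noetherian on both sides and has a balanced dualizing complex.
\item There is an autoequivalence $M\mapsto M\omega$ of $\coh X$ such that $\omega[2]$ is a Serre functor on $D^{b}(\coh X)$. Thus
$$\Ext^{i}(M,N)^{*}\cong\Ext^{2-i}(N,M\omega).$$
Both $\omega$ and its inverse are induced by graded bimodules which are finitely generated on each side.
\item $H^{1}(Q)=0$ whenever $Q$ has Gelfand--Kirillov dimension one.
\item For all $M$ and $N$, the function $n\mapsto\chi(M,N(n))$ is a polynomial.
\end{enumerate}
\end{definition}

Conditions (1)--(3) hold for the smooth projective surfaces of Chan and Nyman \cite[Section 4]{CN}. Condition (4) is an additional hypothesis, a weak form of the Riemann--Roch theorem.

If the Euler form has finite rank, then (4) holds for some Veronese subring of $A$, which has the same $\coh X$ and the same $D$. Indeed, $\chi(M,N(n))$ grows at most quadratically as $n\to\infty$, so by Kronecker's theorem the eigenvalues of the shift on the numerical Grothendieck group are roots of unity. The rank is finite whenever $D^{b}(\coh X)$ is smooth as a dg category; see \cite[Theorem 6.1]{Tab} for positive characteristic.

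\section{The main results}

Our principal result is Theorem \ref{thm.finite}:

\begin{main}
Let $X$ be a smooth surface over $\Fbar$. Suppose that the Euler form is not symmetric, or that $X$ has infinitely many points of the same multiplicity. Then $D$ is finite over its centre.
\end{main}

The Euler form is symmetric exactly when $\omega$ acts trivially on numerical classes. For a commutative surface this means that the canonical class is numerically trivial. The theorem therefore covers the analogues of del Pezzo surfaces, ruled surfaces, properly elliptic surfaces and surfaces of general type. In characteristic zero we treat the analogues of K3 and abelian surfaces (Theorem \ref{thm.cy}):

\begin{main}
Let $X$ be a smooth surface over an algebraically closed field of characteristic zero. If $\omega$ is isomorphic to the identity functor, then $D$ is finite over its centre.
\end{main}

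{\it Remark.} In both theorems the centre $Z$ is the function field of a commutative surface, as Artin's list requires. The ring $D\otimes_{k}Z$ is noetherian by (1), hence so is $Z\otimes_{k}Z$, and $Z$ is finitely generated by \cite{Vam}. Its transcendence degree is at most two by the growth of $A$. If it were smaller, Tsen's theorem would put $A$ in a twisted polynomial ring over the function field of a curve, and $A$ would grow too slowly.

Over an arbitrary algebraically closed field we prove the following (Theorems \ref{thm.primes} and \ref{thm.exist}).

\begin{main}
Let $X$ be a smooth surface such that the linear coefficient of the Hilbert polynomial of $A$ is non-zero. Then $X$ has infinitely many points of the same multiplicity. If $D$ is not finite over its centre, then the set of graded prime ideals $\pp$ with $\operatorname{GKdim}A/\pp=2$ is finite and non-empty.
\end{main}

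By \cite{AS}, $\operatorname{Proj}A/\pp$ is given by an order on a commutative projective curve. For a commutative surface the linear coefficient is $-K\cdot H/2$. If $A$ is Artin--Schelter Gorenstein, it is a positive multiple of the Gorenstein parameter. When it is non-zero, $\chi(\OO,\OO(1))\neq\chi(\OO(1),\OO)$, so the Euler form is not symmetric.

We do not prove Artin's conjecture in full. Singular surfaces are not treated, and over fields other than $\Fbar$ we do not classify the function fields which are infinite over their centres. Over $\Fbar$, the only smooth surfaces left open have a symmetric Euler form and finitely many points of each multiplicity.

\section{Organization of the paper}

Chapter 2 contains preliminaries. In Chapter 3 we divide irreducible curves into ordinary and special ones. Special curves carry infinitely many points, while Serre duality imposes uniform bounds on ordinary ones.

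In Chapter 4 we construct points. We place a curve $N$ in a complete family $\{M_{s}\}$ and consider a Chern number of the complex which computes $\Ext^{*}(N,M_{s}(n))$. This number is a polynomial in $n$, and it is non-zero at $n=0$ because $N$ is a member of the family. It is therefore non-zero for almost all $n$. This forces maps between curves with different Hilbert polynomials, and their cokernels supply points.

The computation at $n=0$ adapts the formula for the diagonal of a moduli space due to Ellingsrud and Str{\o}mme \cite{ES}, Beauville \cite{Bea} and Markman \cite{Mar}. Rains \cite{Rai2} has used that formula on non-commutative rational surfaces.

In Chapter 5 we pass from points to prime ideals. In Chapter 6 we show that, over a finite field, a long chain of points on an ordinary curve violates the bounds of Chapter 3. Chapter 7 treats surfaces with trivial canonical bimodule.

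\section{Advice to the reader}

The main ideas are in Proposition \ref{prop.bound}, Theorem \ref{thm.chain} and Proposition \ref{prop.zimin}. Much of the rest is needed because a point of a non-commutative surface need not move in a family, as Smith and Van den Bergh found on quadrics \cite{SV}.

\section{Notation and conventions}

Throughout, $X$ is a smooth surface. Modules and ideals are graded, and elements are homogeneous. We write $\hom$ and $\ext^{i}$ for dimensions, $\chi(M)=\chi(\OO,M)$ and $\Gamma_{*}M=\bigoplus_{n\in\mathbb{Z}}H^{0}(M(n))$.

By \cite[Theorem 6.3]{VdB}, $A$ satisfies the condition $\chi$ of \cite{AZ1} on both sides. So for $n\gg0$ we have $H^{0}(M(n))=M_{n}$ and $H^{i}(M(n))=0$ for $i>0$. Hence $\chi(M(n))$ is the Hilbert polynomial of $M$. Its degree is the {\bf dimension} of $M$, and its normalized leading coefficient is the {\bf multiplicity} $e(M)$. The zero object has dimension $-1$.

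An object of dimension at most zero is called {\bf finite}. It has a composition series whose factors are points. The set of isomorphism classes of points of multiplicity at most $\mu$ is denoted by $\PP_{\mu}$. Points are always counted up to isomorphism.

We let $\Lambda$ be the Grothendieck group of $\coh X$ modulo the kernel of the Euler form. The left and right kernels agree by Serre duality. The {\bf class} $[M]$ of $M$ is its image in $\Lambda$.

\chapter{Curves, Points and Families}

In this chapter we collect the properties of objects of dimension at most one which will be used later.

\section{Curves}

\begin{definition}
A {\bf curve} is an object of dimension one with no non-zero finite subobject. It is {\bf irreducible} if all its proper quotients are finite. Two curves are {\bf isogenous} if they become isomorphic in the category $\mathsf{C}$ of objects of dimension at most one modulo finite objects.
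\end{definition}

Every curve $N$ has a finite filtration whose quotients are irreducible curves. To construct one, choose a subobject which is maximal among the non-zero subobjects of least multiplicity, and use induction. We call these quotients the {\bf factors} of $N$. They are its composition factors in $\mathsf{C}$, and we write $\ell(N)$ for their number.

A non-zero map from an irreducible curve to a curve is injective. In particular, an irreducible curve has only scalar endomorphisms.

For $0\neq a\in A_{m}$ with $m>0$, let $W_{a}$ be the image of $A/aA$ in $\coh X$. Let $\Lambda_{1}\subset\Lambda$ be the subgroup generated by the classes of curves.

\begin{lemma}\label{lem.basic}
Let $Q$ be finite and let $N$ be a curve.
\begin{enumerate}
\item The functor $\omega$ preserves dimension.
\item We have $H^{i}(Q)=0$ for $i>0$, and
$$\Ext^{1}(Q,\OO(n))=0,\qquad\Ext^{2}(N,Q)=0,\qquad\chi(W_{a}(n),Q)=0.$$
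\item $W_{a}$ is a curve. Every object of dimension at most one is a quotient of a finite sum of objects $W_{a}(n)$.
\item $\Lambda=\mathbb{Z}[\OO]+\Lambda_{1}$, and $[\OO\omega^{i}(n)]-[\OO]\in\Lambda_{1}$ for all $i$ and $n$.
\item $[N(n)]=[N]+n([N(1)]-[N])$.
\end{enumerate}
\end{lemma}

\begin{proof}
If a bimodule $J$ is finitely generated on the left, then $M\otimes_{A}J$ is a quotient, as a graded vector space, of a finite sum of shifts of $M$. So $\dim M\otimes_{A}J\leq\dim M$, which gives (1).

Since $A$ is a domain, $\OO$ has no non-zero subobject of dimension less than two. The vanishing statements in (2) now follow from Serre duality and Definition \ref{def.smooth}(3). The last equality holds because the Hilbert polynomial of $Q$ is constant.

The vanishing of $\Hom(Q,\OO)$ and $\Ext^{1}(Q,\OO(-m))$ shows that $W_{a}$ is a curve. Each generator of a module of dimension at most one is killed by some $a\neq0$. This proves (3).

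By (3), $\Lambda_{1}$ contains the classes of all objects of dimension at most one. The quotient of $\coh X$ by these objects is the category of finite dimensional $D$-modules. In it, both $\OO$ and $\OO\omega^{i}(n)$ are simple. This proves (4).

Finally, let $P_{\bullet}$ be a free resolution of a module $E$. For $n\gg0$ and $i\leq2$, the space $\Ext^{i}(E,N(n))$ is a subquotient of $\Hom(P_{i},N(n))$. So the polynomial $\chi(E,N(n))$ has degree at most one, and (5) follows.
\end{proof}

\begin{lemma}\label{lem.embed}
Every irreducible curve $N$ embeds in some $W_{a}(n)$.
\end{lemma}

\begin{proof}
For $j\gg0$ we have $\chi(N\omega(-j))<0$, so $\Ext^{1}(N,\OO(j))\cong H^{1}(N\omega(-j))^{*}$ is non-zero. Choose a non-split extension
$$0\to\OO(j)\to L\to N\to0.$$
Suppose $L$ has a non-zero subobject $T$ of dimension at most one. Then $L/T$ is an extension of a finite object by $\OO(j)$. It splits by Lemma \ref{lem.basic}(2), which gives a retraction $L\to\OO(j)$, a contradiction.

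So $L$ is torsion-free of rank one. As $A$ is an Ore domain on both sides, $L$ embeds in $\OO(n)$ for all $n\gg0$. The composite $\OO(j)\to\OO(n)$ is then multiplication by some $a\in A_{n-j}$, and $N\subset W_{a}(n)$.
\end{proof}

\section{Families}\label{sec.families}

A {\bf family} over a $k$-scheme $S$ of finite type is a locally finitely generated graded $A\otimes\OO_{S}$-module $\mathcal{M}$ whose graded pieces are locally free in large degree. Its fibre at $s$ is written $M_{s}$.

We use the following results of Artin and Zhang \cite[Sections C and E]{AZ2}. They apply by Definition \ref{def.smooth}(1); see also \cite[Sections 2--4]{CN}.
\begin{itemize}
\item Generic flatness holds. So an object defined over an extension field of $k$ comes from a family over an integral variety.
\item For $n\gg0$, independently of $s$, the fibre of $\mathcal{M}_{n}$ at $s$ is $H^{0}(M_{s}(n))$, and $H^{i}(M_{s}(n))=0$ for $i>0$.
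\item The quotients of a finitely generated module with a given Hilbert function are parameterized by a projective scheme \cite[Theorem E4.3]{AZ2}.
\item The quotients of an object $E$ of $\coh X$ are parameterized by a scheme $\Hilb(E)$. It is locally of finite type and is a countable union of projective closed subschemes \cite[Theorem E5.1]{AZ2}. In particular, the closure of each of its points is projective. At a quotient $M$ with kernel $L$, the tangent space is $\Hom(L,M)$ and the obstructions lie in $\Ext^{1}(L,M)$.
\end{itemize}

Let $\mathcal{N}$ be a family over an affine variety $U$. Apply $\Hom(-,\mathcal{M})$ to a free resolution of $\mathcal{N}_{\geq n}$, where $n\gg0$. The result is a complex of vector bundles on $U\times S$ whose fibres compute $\Ext^{*}(N_{u},M_{s})$. Since these groups vanish above degree two, it can be truncated to a complex of vector bundles
\begin{equation}\label{eq.V}
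V^{0}\to V^{1}\to V^{2}.
\end{equation}
If all the groups $\Ext^{2}(N_{u},M_{s})$ vanish, we may take $V^{2}=0$.

It follows that $\ext^{i}$ is upper semicontinuous and that $[M_{s}]$ is locally constant. The non-zero maps $N_{u}\to M_{s}$, up to scalars, form a closed subscheme of the projective bundle of lines in $V^{0}$. For a map of families, the locus where it vanishes is closed. The locus where it is surjective is open, because $A$ is generated in degree one.

Now suppose $\End(M)=k$. Choose a surjection $E=\OO(-m)^{r}\to M$, with kernel $L$, such that $H^{i}(M(m))=0$ for $i>0$. Then $\Ext^{1}(L,M)\cong\Ext^{2}(M,M)$, and there is an exact sequence
\begin{equation}\label{eq.tangent}
0\to k\to\Hom(E,M)\to\Hom(L,M)\to\Ext^{1}(M,M)\to0.
\end{equation}
The last map is the Kodaira--Spencer map. Put $f=\hom(E,M)-1$. The tangent space of $\Hilb(E)$ at $M$ has dimension $f+\ext^{1}(M,M)$. Near $M$, the quotients isomorphic to any fixed object form a set of dimension at most $f$, since they are given by surjections onto that object up to scalars.

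\begin{lemma}\label{lem.bounded}
The finite objects of multiplicity at most $\mu$ have only finitely many classes. If $A$ is defined over a finite field $F$, then only finitely many of them are defined over $F$, up to isomorphism.
\end{lemma}

\begin{proof}
Let $Q$ be finite and put $P=\Gamma_{*}Q$. Each $P_{n}$ has dimension $e(Q)$. Let $G_{\bullet}$ be the minimal free resolution of the left module $k$. By the condition $\chi$, its dual $G_{\bullet}^{\vee}$ is exact in $\coh X$. The terms of $G_{\bullet}^{\vee}$ are acyclic for $\Hom(-,Q(n))$. So are its kernels, by dimension shifting, because $\Ext^{3}=0$. Hence $P\otimes_{A}G_{\bullet}=\bigoplus_{n}\Hom(G_{\bullet}^{\vee},Q(n))$ is exact, and
$$\Tor_{i}^{A}(P_{\geq0},k)\cong\Tor_{i+1}^{A}(P/P_{\geq0},k).$$
The right side lies in degrees less than the largest degree of a generator of $G_{i+1}$. So $P_{\geq0}$ is generated in degree zero, and the degrees of its relations are bounded independently of $Q$.

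Over $F$ there are only finitely many such modules with at most $\mu$ generators. Over $k$ they lie in finitely many projective Hilbert schemes, on which the class is locally constant.
\end{proof}

\section{Annihilators}

Let $M$ be a point or an irreducible curve, represented by a module with no non-zero finite dimensional submodule. Suppose an ideal $J$ kills a non-zero submodule $M'$. Then $MJ$ is a quotient of $(M/M')\otimes_{A}J$, so it has smaller dimension than $M$ and must vanish. Thus $\ann M=\ann M'$. It follows that $\ann M$ is prime, that it kills $\Gamma_{*}M$, and that it is unchanged by shifts and, for curves, by isogeny.

The {\bf dimension} of a prime $\pp$ means the dimension of $A/\pp$ in $\coh X$. Non-zero primes have dimension at most one, and $A_{>0}$ is the only prime of dimension $-1$.

We use the graded Goldie theorem \cite{GS}. For a prime noetherian graded ring, it says that every essential graded one-sided ideal contains a homogeneous regular element, and that inverting these elements gives a graded simple artinian ring.

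\begin{lemma}\label{lem.primes}
Let $\pp$ be a prime of dimension $d\in\{0,1\}$, let $B=A/\pp$, and let $a\neq0$ have positive degree.
\begin{enumerate}
\item Non-zero right ideals of $B$ have dimension $d$. Proper quotient rings of $B$ have smaller dimension.
\item The element $a$ is regular in $B$ if and only if $\dim B/aB<d$. In that case $\dim B/aB=d-1$.
\item If $J$ is a right ideal with $\dim B/J<d$, then $J$ contains a regular element of positive degree.
\item If $a$ is not regular in $B$, then $\pp$ is the annihilator of a quotient of $W_{a}$ which is a point (if $d=0$) or an irreducible curve (if $d=1$).
\end{enumerate}
\end{lemma}

\begin{proof}
A prime noetherian ring embeds in a finite sum of copies of any non-zero right ideal. This gives the first assertion of (1). Comparing the Hilbert polynomials of the kernel and cokernel of left multiplication by $a$ gives (2). Non-zero ideals contain regular elements, so the rest of (1) follows. In (3), $J\cap B_{>0}$ is essential by (1).

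In (4), $B/aB$ has dimension $d$, so it has a quotient of the stated kind. The annihilator of that quotient contains $\pp$ and has dimension at least $d$. It equals $\pp$ by (1).
\end{proof}

\chapter{Ordinary and Special Curves}

In this chapter we relate the endomorphisms of a curve in $\mathsf{C}$ to the points which lie on it.

\begin{definition}
An irreducible curve $Y$ is {\bf special} if $\End_{\mathsf{C}}(Y)\neq k$. A curve is {\bf ordinary} if none of its factors is special.
\end{definition}

Both notions are preserved by isogeny, by shifts and by $\omega$. On a commutative surface every irreducible curve is special.

\section{Bounds on ordinary curves}

A subobject $M\subset N$ is {\bf cofinite} if $N/M$ is finite.

\begin{proposition}\label{prop.bound}
Fix an ordinary curve $N$, an object $E$ of dimension at most one, and $\kappa\in\Lambda_{1}$. As $M'\subset M$ range over the cofinite subobjects of $N$, the numbers
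$$\hom(E,M/M'),\qquad\chi(\kappa,M),\qquad\chi(M,\kappa)$$
are bounded.
\end{proposition}

\begin{proof}
If $C$ and $C'$ are curves, then $\Hom(C,C')$ embeds in $\Hom_{\mathsf{C}}(C,C')$. If one of them is ordinary, comparing factors and using Serre duality gives
\begin{equation}\label{eq.hom}
\hom(C,C')\leq\ell(C)\ell(C'),\qquad\ext^{2}(C,C')\leq\ell(C)\ell(C').
\end{equation}

Choose a surjection $W\to E$, where $W$ is a finite sum of objects $W_{a}(n)$. By Lemma \ref{lem.basic}(2), $\chi(W,M')=\chi(W,N)$. Together with \eqref{eq.hom}, this bounds $\ext^{1}(W,M')$. The first assertion follows from
$$\hom(E,M/M')\leq\hom(W,M/M')\leq\hom(W,M)+\ext^{1}(W,M').$$

Now let $C$ be a curve. By \eqref{eq.hom}, $\chi(C,M)$ is bounded above. Since $\Ext^{2}(C,N/M)=0$, we also have
$$\chi(C,M)\geq\chi(C,N)-\hom(C,N/M),$$
which is bounded below by the first assertion. So $\chi(\kappa,M)$ is bounded for every $\kappa\in\Lambda_{1}$. Finally, $\chi(M,\kappa)=\chi(\kappa\omega^{-1},M)$.
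\end{proof}

\begin{corollary}\label{cor.few}
Only finitely many points are quotients of a given ordinary curve.
\end{corollary}

\begin{proof}
If distinct points $p_{1},\ldots,p_{r}$ are quotients of $N$, then so is their direct sum $Q$, and $\hom(N,Q)\geq r$.
\end{proof}

\begin{corollary}\label{cor.steps}
Let $N=N_{0}\supset N_{1}\supset\cdots$ be cofinite subobjects of an ordinary curve, and put $Q_{j}=N_{j}/N_{j+1}$. Suppose $[Q_{j}]=[Q_{0}]\theta^{j}$, where $\theta=\omega^{i}(n)$. Then the multiplicities of the $Q_{j}$ are bounded.
\end{corollary}

\begin{proof}
Let $\kappa=[\OO\theta^{-1}]-[\OO]\in\Lambda_{1}$. Then $\chi(Q_{j+1})-\chi(Q_{j})=\chi(\kappa,Q_{j})$. Summing gives $\chi(Q_{j})=\chi(Q_{0})+\chi(\kappa,N_{0})-\chi(\kappa,N_{j})$, which is bounded.
\end{proof}

\section{Points on special curves}

\begin{proposition}\label{prop.pencil}
A special curve $Y$ is isogenous to an irreducible curve which has infinitely many points of the same class as quotients.
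\end{proposition}

\begin{proof}
Since $\End_{\mathsf{C}}(Y)\neq k$, there are irreducible curves $M$ and $N$ isogenous to $Y$ with $\hom(M,N)\geq2$. Choose them so that $\mu=\chi(N)-\chi(M)$ is minimal. Non-zero maps $M\to N$ are injective and $\End(N)=k$, so $\mu>0$.

Let $\phi,\psi:M\to N$ be linearly independent. For $t\in k$, the cokernel $Q_{t}$ of $\phi-t\psi$ is finite of multiplicity $\mu$. We claim that each point $q$ is a quotient of $Q_{t}$ for only finitely many $t$.

Otherwise the pencil $\phi^{*}-t\psi^{*}:\Hom(N,q)\to\Hom(M,q)$ has a kernel over $k(t)$. This kernel contains a polynomial $v_{0}+\cdots+v_{j}t^{j}$ with $v_{j}\neq0$. Thus
$$\phi^{*}v_{0}=0,\qquad\phi^{*}v_{i}=\psi^{*}v_{i-1}\quad(1\leq i\leq j),\qquad\psi^{*}v_{j}=0.$$
Let $V$ be the span of the $v_{i}$ and let $V'=\psi^{*}V$. Then $\phi^{*}V\subset V'$ and $\dim V'<\dim V$. Let $N'\subset N$ and $M'\subset M$ be the common kernels of $V$ and of $V'$. The maps $\phi$ and $\psi$ restrict to independent maps $M'\to N'$, and
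$$\chi(N')-\chi(M')=\mu-(\dim V-\dim V')e(q)<\mu.$$
This contradicts the choice of $\mu$ and proves the claim.

Hence infinitely many members of $\PP_{\mu}$ are quotients of $N$. By Lemma \ref{lem.bounded}, infinitely many of these have the same class.
\end{proof}

\begin{lemma}\label{lem.pi}
Suppose an irreducible curve $Y$ has infinitely many points of class $\pi$ as quotients. Then $\chi(\pi,\pi\omega^{i})=0$ for all $i\in\mathbb{Z}$.
\end{lemma}

\begin{proof}
Put $\pi'=\pi\omega^{i}$. Infinitely many points have class $\pi'$. Choose points $p$ and $p'$ of classes $\pi$ and $\pi'$ such that $p'$ is neither $p$ nor $p\omega$. Then $\chi(\pi,\pi')=-\ext^{1}(p,p')\leq0$.

For the opposite inequality, let $Y_{j}$ be the kernel of a surjection from $Y$ to a sum of $j$ distinct points of class $\pi$. A non-zero map $\OO(-n)\to Y_{j}$ has finite cokernel. Choose $p'$ of class $\pi'$ which is not a composition factor of this cokernel. Then
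$$\chi(Y,\pi')-j\chi(\pi,\pi')=\chi(Y_{j},p')\leq\hom(Y_{j},p')\leq\hom(\OO(-n),p')=\chi(\OO,\pi').$$
As $j$ is arbitrary, $\chi(\pi,\pi')\geq0$.
\end{proof}

\chapter{Construction of Points}

In this chapter we produce subobjects of an irreducible curve, and hence points on it.

\section{Statement of the main theorem}

\begin{theorem}\label{thm.chain}
Let $N$ be an ordinary irreducible curve with $[N\omega]\neq[N]$. Then there are an autoequivalence $\theta=\omega^{-1}(n)$ and an infinite chain of cofinite subobjects
$$N=N_{0}\supsetneq N_{1}\supsetneq N_{2}\supsetneq\cdots$$
with $[N_{j}]=[N]\theta^{j}$. The multiplicities of the quotients $N_{j}/N_{j+1}$ are bounded.
\end{theorem}

Apart from the last assertion, the hypothesis that $N$ is ordinary is used only through the following lemma.

\begin{lemma}\label{lem.constant}
If $N$ is an ordinary curve, then $\chi(N,N(n))$ is independent of $n$.
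\end{lemma}

\begin{proof}
It is a polynomial of degree at most one by Lemma \ref{lem.basic}(5). It is bounded above on $\mathbb{Z}$ by \eqref{eq.hom}.
\end{proof}

\section{A complete family of curves}\label{sec.complete}

In this section and the next, $N$ is an irreducible curve such that $c=-\chi(N,N(n))$ is independent of $n$. Put $d=\ext^{1}(N,N)$, so that $d>c$.

Choose $E\to N$ and $f$ as in Section \ref{sec.families}, and assume that $\Hilb(E)$ is smooth at $N$. Let $U$ be a small smooth irreducible affine neighbourhood of this point, with universal quotient $\{N_{u}\}$. Then $\dim U=f+d$.

The closure of $U$ in $\Hilb(E)$ may parameterize objects with finite subobjects. To avoid these, we complete the family using subobjects of the curves $W_{a}(n)$.

\begin{lemma}\label{lem.family}
There are an integral projective variety $S$, a family $\mathcal{M}$ over $S$ of curves of class $[N]$, a dense open subset $S^{\circ}$, and a dominant generically finite map $g:S^{\circ}\to U$ with $M_{s}\cong N_{g(s)}$. In characteristic zero we may take $S$ smooth and $g$ \'etale.
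\end{lemma}

\begin{proof}
Let $K$ be an algebraic closure of $k(U)$, and let $N_{\eta}$ be the generic member of the family, regarded over $K$. We first show that $N_{\eta}$ is an irreducible curve.

The pairs $(u,x)\in U\times\Hilb(E)$ such that the quotient $x$ factors through $N_{u}$ form a closed set. A quotient of $N_{\eta}$ gives a point of this set. The closure of that point is proper and dominant over $U$, so it maps onto $U$. Hence $N$ has a quotient with the same Hilbert polynomial. This polynomial is either constant or equal to that of $N$, as required.

By Lemma \ref{lem.embed} over $K$, there is an embedding $N_{\eta}\subset W_{a}(n)$ with $a\in A_{m}\otimes K$. Let $\mathbb{P}$ be the projective space of lines in $A_{m}$. Let $T\subset\mathbb{P}\times\Hilb(\OO(n))$ be the closed set of pairs $(b,G)$ such that $\OO(n)\to G$ factors through $W_{b}(n)$.

The objects $W_{b}(n)$ form a family, because $A$ is a domain. So the kernels of the surjections $W_{b}(n)\to G$ form a family over $T$. Each non-zero member is a curve, being a subobject of $W_{b}(n)$.

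The pair $(a,W_{a}(n)/N_{\eta})$ and the generic point of $U$ define a $K$-point of $\overline{U}\times T$, where $\overline{U}$ is a projective completion of $U$. Let $S$ be its closure and let $g$ be the first projection. Since $K$ is algebraic over $k(U)$, the map $g$ is generically finite. The two families are isomorphic at the geometric generic point of $S$, so their fibres are isomorphic on a dense open set. In characteristic zero, replace $S$ by a resolution and shrink $S^{\circ}$.
\end{proof}

\begin{lemma}\label{lem.general}
For general $u\in U$ and all $s\in S$, every non-zero map $N_{u}\to M_{s}$ or $M_{s}\to N_{u}$ is an isomorphism. The set $Z_{u}=\{s:M_{s}\cong N_{u}\}$ is closed and meets $S^{\circ}$. Furthermore, $\dim Z_{u}\leq f$ and $\dim(Z_{u}\setminus S^{\circ})<f$.
\end{lemma}

\begin{proof}
The curves $N$ and $M_{s}$ have the same Hilbert polynomial, and $N$ is irreducible. So the first assertion holds for $N$ itself. The non-zero maps which are not surjective form, up to scalars, a scheme projective over $U$. Its image is closed and omits the point $N$. After shrinking $U$, the first assertion therefore holds for all $u$.

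The set $\{(u,s):N_{u}\cong M_{s}\}$ is now closed, and its fibres over $S$ have dimension at most $f$. So it has dimension at most $\dim S+f$, and its part over $S\setminus S^{\circ}$ has smaller dimension than this bound. Since $\dim S=\dim U$, the dimension estimates follow. Finally, $Z_{u}$ meets $S^{\circ}$ because $g$ is dominant.
\end{proof}

\section{A Chern number}

For $G\in\coh X$, let $V(G)$ be the class in the Grothendieck group of vector bundles on $S$ of the complex \eqref{eq.V} which computes $\Ext^{*}(G,M_{s})$. Let $h$ be a very ample divisor on $S$, and put
$$P(G)=\int_{S}c_{d}(-V(G))\,h^{f}.$$

\begin{lemma}\label{lem.poly}
$P(G)$ depends only on $[G]$, and $P(N(n))$ is a polynomial in $n$.
\end{lemma}

\begin{proof}
Let $\mathcal{F}$ be a coherent sheaf on $S$. Serre's finiteness and vanishing theorems hold, with their usual proofs, for sheaves with coefficients in the noetherian ring $A$. So for $j\gg0$ the $A$-module $L_{j}=H^{0}(S,\mathcal{M}\otimes\mathcal{F}(jh))$ is finitely generated, and the higher cohomology vanishes.

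Compute $V(G)$ from a free resolution of a high truncation of $G$. After tensoring with $\mathcal{F}(jh)$, the terms of the resulting complex are acyclic, and its global sections compute $\Ext^{*}(G,L_{j})$. Thus
$$\chi(S,V(G)\otimes\mathcal{F}(jh))=\chi(G,L_{j}).$$
The left side is a polynomial in $j$. Hence $\chi(S,V(G)\otimes\mathcal{F})$ is an additive function of $[G]\in\Lambda$.

By the Riemann--Roch theorem \cite[Section 18.3]{Ful}, this number is $\int\ch(V(G))\cap\tau(\mathcal{F})$, and the classes $\tau(\mathcal{F})$ span the rational Chow group of $S$. So $\int\ch_{i}(V(G))\cap z$ is additive in $[G]$, for every $i$ and every cycle $z$.

The class $c_{d}$ is a polynomial in the $\ch_{i}$. Applying the last statement to one factor at a time shows that $P$ is a polynomial function on $\Lambda$. Now use Lemma \ref{lem.basic}(5).
\end{proof}

\begin{corollary}\label{cor.maps}
Suppose $P(N)\neq0$. Then for all $n\ll0$ the following holds. If $N'$ is an irreducible curve of class $[N]$, there is an $s\in S$ with $\Hom(M_{s}(n),N'\omega)\neq0$.
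\end{corollary}

\begin{proof}
By Lemma \ref{lem.poly}, $P(N'(-n))=P(N(-n))\neq0$ for $n\ll0$. For $n<0$ we have $\Hom(N',M_{s}(n))=0$, since a non-zero map would be injective with a cokernel of negative Hilbert polynomial.

Suppose $\Ext^{2}(N',M_{s}(n))$ also vanished for every $s$. Then $-V(N'(-n))$ would be the class of a vector bundle of rank $c$. As $d>c$, this would give $P(N'(-n))=0$. So some $\Ext^{2}(N',M_{s}(n))$ is non-zero, and Serre duality gives the result.
\end{proof}

\section{The proof of Theorem \ref{thm.chain}}

The positive integers $e(N\omega^{i})$ cannot decrease forever. Replacing $N$ by some $N\omega^{i}$, we may assume that $e(N\omega)\geq e(N)$.

Let $\mathcal{I}$ be the set of irreducible curves of class $[N]$. Suppose $N'\in\mathcal{I}$ and $M$ is a curve of class $[N]$. The image of a non-zero map $M(n)\to N'\omega$ has multiplicity $e(N\omega)\geq e(M)$. So the map is injective, and $M\in\mathcal{I}$.

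We claim that there is an integer $n$ with the following property:
\begin{quote}
for each $N'\in\mathcal{I}$ there are $M\in\mathcal{I}$ and a proper inclusion $M(n)\subsetneq N'\omega$.
\end{quote}

If $n=0$ has this property, there is nothing to prove. Otherwise there is an $N^{*}\in\mathcal{I}$ such that $N^{*}\omega$ has no proper subobject of class $[N]$. Since $[N\omega]\neq[N]$, we get $\Hom(M,N^{*}\omega)=0$ for every curve $M$ of class $[N]$. Equivalently, $\Ext^{2}(N^{*},M)=0$.

In particular $\Ext^{2}(N^{*},N^{*})=0$. So the Hilbert scheme is smooth at $N^{*}$, and by Lemma \ref{lem.constant} the last two sections apply to $N^{*}$, with $d=c+1$.

By semicontinuity and the properness of $S$, for general $u$ we have $\Ext^{2}(N_{u},M_{s})=0$ for all $s$. So $V(N_{u})$ is represented by a map of vector bundles $V^{0}\to V^{1}$ whose ranks differ by $c$. This map fails to be injective exactly on $Z_{u}$. By Lemma \ref{lem.general}, $Z_{u}$ is non-empty and has codimension at least $c+1$.

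The Thom--Porteous formula \cite[Theorem 14.4]{Ful} says that such a locus has codimension at most $c+1$. It also says that, when equality holds, $c_{c+1}(V^{1}-V^{0})\cap[S]$ is represented by a positive cycle whose support is the locus. Hence $P(N^{*})=P(N_{u})>0$.

Corollary \ref{cor.maps} now gives an inclusion $M_{s}(n)\subset N'\omega$ for each $N'\in\mathcal{I}$, with $n\ll0$ independent of $N'$. The inclusion is proper because $\chi(N(n))<\chi(N\omega)$ for $n\ll0$. This proves the claim.

Put $\theta=\omega^{-1}(n)$. Given $N_{j}$, apply the claim to $N'=N_{j}\theta^{-j}$ and set $N_{j+1}=M\theta^{j+1}$. The last assertion of the theorem follows from Corollary \ref{cor.steps}. \qed

\chapter{Curves of Points}

In this chapter we prove the third theorem of the introduction. Put
$$I_{\mu}=\bigcap_{p\in\PP_{\mu}}\ann p.$$
Every map from $\OO$ to a member of $\PP_{\mu}$ factors through $A/I_{\mu}$.

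\section{Surfaces which are not finite over their centres}

The next result is a variant of Chan's criterion \cite[Theorem 5.5]{Cha}.

\begin{proposition}\label{prop.pi}
If $I_{\mu}=0$ for some $\mu$, then $D$ is finite over its centre.
\end{proposition}

\begin{proof}
For $a\neq0$, let $T_{a}=\{p\in\PP_{\mu}:H^{0}(p)a\neq0\}$. This set is non-empty, since $I_{\mu}=0$ and $\PP_{\mu}$ is closed under shifts. We have $T_{ax}\subset T_{a}$. So by the Ore condition some ultrafilter on $\PP_{\mu}$ contains every $T_{a}$.

Let $K$ be the corresponding ultrapower of $k$, and let $P_{n}$ be the ultraproduct of the spaces $H^{0}(p(n))$. Then $P=\bigoplus_{n\geq0}P_{n}$ is an $A\otimes K$-module with $\dim_{K}P_{n}\leq\mu$, and $P_{0}a\neq0$ for all $a\neq0$.

If every element of $P_{0}$ were $A$-torsion, a single $a\neq0$ would kill a $K$-basis of $P_{0}$. So the quotient $\overline{P}$ of $P$ by its $A$-torsion submodule is non-zero. Non-zero elements of $A$ act injectively on $\overline{P}$. Hence $\dim_{K}\overline{P}_{n}$ is eventually a positive constant, and they act bijectively in large degree.

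It follows that $D$ acts $K$-linearly on $\overline{P}_{n}$ for $n\gg0$. So $D$ satisfies a polynomial identity, and Kaplansky's theorem applies.
\end{proof}

\begin{corollary}\label{cor.special}
Suppose $D$ is not finite over its centre. Then a special curve exists if and only if some $\PP_{\mu}$ is infinite.
\end{corollary}

\begin{proof}
One implication is Proposition \ref{prop.pencil}. For the other, $A/I_{\mu}$ has dimension at most one and has every member of $\PP_{\mu}$ as a quotient. If $\PP_{\mu}$ is infinite, the quotient of $A/I_{\mu}$ by its largest finite subobject is a curve with infinitely many point quotients. It is not ordinary, by Corollary \ref{cor.few}.
\end{proof}

\begin{proposition}\label{prop.ordinary}
Suppose $D$ is not finite over its centre. Let $a\neq0$ have positive degree and be regular modulo every one-dimensional prime which contains some $I_{\mu}$. Then $W_{a}$ is ordinary.
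\end{proposition}

\begin{proof}
Suppose not. Taking the first special factor in a filtration, we find $N\subset W_{a}$ and a surjection $N\to Y$, where $Y$ is special and $G=W_{a}/N$ is zero or an ordinary curve.

{\it Step 1: $Y$ itself has infinitely many points of some class $\pi$ as quotients.} By Proposition \ref{prop.pencil}, this is true of an isogenous curve $Y'$. The kernels of the maps from $Y'$ to these points intersect in zero. So $\pp=\ann Y'=\ann Y$ contains some $I_{\mu}$. By Proposition \ref{prop.pi} it is non-zero, so $B=A/\pp$ has dimension one.

By Lemma \ref{lem.primes}(2), $Y$ is a torsion-free $B$-module. Goldie's theorem, applied on both sides, gives a non-zero map from $Y$ to a shift of $B$. Since $Y'$ is a faithful $B$-module, we can compose this with a map to a shift of $Y'$ to obtain a non-zero map $Y\to Y'(n)$. Its cokernel is finite. So all but finitely many point quotients of $Y'(n)$ are quotients of $Y$.

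{\it Step 2: these points are quotients of $W_{a}$.} For each $j$ there is a subobject $Y_{j}\subset Y$ of class $[Y]-j\pi$. It is special, while $G$ and $G\omega$ have no special factor. So $\Hom(G,Y_{j})=\Hom(Y_{j},G\omega)=0$, and $\chi(G,Y_{j})\leq0$. As $j$ is arbitrary, $\chi(G,\pi)\geq0$.

Let $p$ be a point quotient of $Y$ of class $\pi$. Since $\Ext^{2}(G,p)=0$, either $\Hom(G,p)\neq0$ or $\Ext^{1}(G,p)=0$. In the second case the surjection $N\to p$ extends to $W_{a}$. In both cases $p$ is a quotient of $W_{a}$.

{\it Step 3: conclusion.} By Step 2, $A/(aA+I_{\mu})$ has infinitely many point quotients for some $\mu$, so it has dimension one. Let $\qq$ be the annihilator of an irreducible curve which is a quotient of it. Then $\qq$ is a one-dimensional prime containing $I_{\mu}$, and $A/(aA+\qq)$ has dimension one. So $a$ is not regular modulo $\qq$, a contradiction.
\end{proof}

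\section{Finiteness of the set of one-dimensional primes}

\begin{lemma}\label{lem.avoid}
Suppose $k$ is uncountable. Let $\mathcal{S}$ be a countable set of primes of dimension zero or one. If some element of positive degree is regular modulo all but finitely many members of $\mathcal{S}$, then some non-zero element of positive degree is regular modulo all of them.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem.primes}(3) to the exceptional primes and take powers. We find $m>0$ such that, for each $\pp\in\mathcal{S}$, some element of $A_{m}$ is regular modulo $\pp$. So for each $\pp$ and $n$, injectivity of multiplication on $(A/\pp)_{n}$ is a non-empty open condition on $A_{m}$. Countably many such conditions can be met at once.
\end{proof}

\begin{theorem}\label{thm.primes}
If $D$ is not finite over its centre, then $A$ has only finitely many one-dimensional primes.
\end{theorem}

\begin{proof}
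We may assume that $k$ is uncountable. Indeed, $D$ embeds in the function field of $A\otimes K$, so the latter satisfies no polynomial identity. Each one-dimensional prime $\pp$ of $A$ is contained in a one-dimensional prime of $A\otimes K$. Distinct primes $\pp$ and $\pp'$ are not contained in the same one, since $A/(\pp+\pp')$ is finite.

Suppose the theorem is false. Each $I_{\mu}$ is non-zero, so only finitely many one-dimensional primes contain it. Choose a countably infinite set $\mathcal{S}$ of one-dimensional primes which includes all of these, for every $\mu$.

Let $0\neq x\in A_{1}$. Since $W_{x}$ has finitely many factors, Lemma \ref{lem.primes}(4) shows that $x$ is regular modulo almost all members of $\mathcal{S}$. By Lemma \ref{lem.avoid}, some $a$ is regular modulo all of them. Then $W_{a}$ is ordinary by Proposition \ref{prop.ordinary}.

Let $\mathcal{S}_{0}$ be the set of zero-dimensional primes which contain two distinct members of $\mathcal{S}$. It is countable. By Corollary \ref{cor.few} and Lemma \ref{lem.primes}(4), $a$ is regular modulo almost all members of $\mathcal{S}_{0}$. So some $b$ is regular modulo every member of $\mathcal{S}\cup\mathcal{S}_{0}$. Again $W_{b}$ is ordinary.

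For each $\pp\in\mathcal{S}$, the object $A/(bA+\pp)$ is finite and non-zero, so it has a point quotient. Suppose two distinct primes gave the same point $p$. Then $\qq=\ann p$ would lie in $\mathcal{S}_{0}$. But $p$ would be a quotient of $A/(bA+\qq)$, which is zero in $\coh X$. So $W_{b}$ has infinitely many point quotients, contrary to Corollary \ref{cor.few}.
\end{proof}

\begin{corollary}\label{cor.through}
If $D$ is not finite over its centre, then every point $p$ is a quotient of an ordinary curve of the form $W_{a}$.
\end{corollary}

\begin{proof}
Let $L$ be the annihilator of a non-zero element of $H^{0}(p)$, so that $A/L$ is finite. Let $\pp_{1},\ldots,\pp_{r}$ be the one-dimensional primes, and put $J_{i}=\bigcap_{j\neq i}\pp_{j}$. Both $J_{i}/(L\cap J_{i})$ and $A/(J_{i}+\pp_{i})$ are finite. By Lemma \ref{lem.primes}(3), some $a_{i}\in L\cap J_{i}$ is regular modulo $\pp_{i}$.

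Taking powers, we may assume that the $a_{i}$ have the same degree. Then $a=\sum a_{i}$ lies in $L$ and is regular modulo every $\pp_{i}$. If $r=0$, take any non-zero $a\in L$. Now apply Proposition \ref{prop.ordinary}.
\end{proof}

\section{The existence theorem}

\begin{lemma}\label{lem.nopoints}
Suppose every $\PP_{\mu}$ is finite. Then this remains true over any algebraically closed extension $K$ of $k$. If $k$ is uncountable, then some $W_{a}$ has no point quotient.
\end{lemma}

\begin{proof}
A point $p$ has only finitely many shifts up to isomorphism. So $A/\ann p$ embeds in a finite sum of shifts of $\Gamma_{*}p$, and $\ann p$ has dimension zero. Hence $A/I_{\mu}$ is finite, and so is $A/J$, where $J=I_{\mu}^{\mu}$.

The ideal $J$ kills $\Gamma_{*}Q$ for every finite $Q$ of multiplicity at most $\mu$. A point over $K$ of multiplicity at most $\mu$ comes from a family of such $Q$ over an integral variety. It is therefore killed by $J$, so it is a quotient of the finite object $(A/J)\otimes K$. This proves the first assertion.

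By Proposition \ref{prop.pencil}, every curve is ordinary. So by Corollary \ref{cor.few} and Lemma \ref{lem.primes}(4), a non-zero element of $A_{1}$ is regular modulo almost all of the countably many primes $\ann p$. If $k$ is uncountable, Lemma \ref{lem.avoid} gives an element $a$ which is regular modulo all of them. Then $A/(aA+\ann p)$ is zero in $\coh X$ for each $p$, so $W_{a}$ has no point quotient.
\end{proof}

\begin{theorem}\label{thm.exist}
Suppose the linear coefficient of the Hilbert polynomial of $A$ is non-zero. Then some $\PP_{\mu}$ is infinite. If $D$ is not finite over its centre, then $A$ has a one-dimensional prime.
\end{theorem}

\begin{proof}
Suppose every $\PP_{\mu}$ is finite. By Lemma \ref{lem.nopoints}, we may assume that $k$ is uncountable and choose $a\in A_{m}$ such that $W=W_{a}$ has no point quotient. All curves are ordinary, by Proposition \ref{prop.pencil}. Serre duality gives
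$$\chi(W\omega)-\chi(W)=\chi(W,\OO)-\chi(\OO,W)=\chi(\OO(-m))-\chi(\OO(m))\neq0.$$
So some factor $N$ of $W$ satisfies $[N\omega]\neq[N]$. Write $N$ as a quotient of $W'\subset W$, where $G=W/W'$ is zero or a curve.

Let $N_{j}$ be the chain given by Theorem \ref{thm.chain}. By Lemma \ref{lem.bounded}, the classes $[N_{j}/N_{j+1}]=[N_{0}/N_{1}]\theta^{j}$ take finitely many values. Since $\theta$ is invertible, they are periodic, say with period $r$. Put $Q=N/N_{r}$, so that $[N_{rj}]=[N]-j[Q]$. By Proposition \ref{prop.bound}, $\chi(G,N_{rj})$ is bounded. Hence $\chi(G,Q)=0$.

Now $\Hom(G,Q)=0$, because $W$ has no point quotient, and $\Ext^{2}(G,Q)=0$. So $\Ext^{1}(G,Q)=0$, and the surjection $W'\to Q$ extends to $W$. As $Q\neq0$, this is a contradiction.

Thus some $\PP_{\mu}$ is infinite. If $D$ is not finite over its centre, then $A/I_{\mu}$ has dimension exactly one. It has an irreducible curve as a quotient, and the annihilator of that curve is a one-dimensional prime.
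\end{proof}

\chapter{Surfaces over $\Fbar$}

In this chapter $k=\Fbar$. The algebra $A$ is finitely presented, and so is the bimodule which induces $\omega$. So they are defined over a finite field $F$, which we may enlarge so that any finite collection of objects is defined over it. The spaces $\Hom$ in $\coh X$ commute with the extension from $F$ to $k$.

\section{Chains of points on an ordinary curve}

The counting argument in the next proof is modelled on the proof that Zimin words are unavoidable \cite{Zim}.

\begin{proposition}\label{prop.zimin}
Let $N$ be an ordinary curve and let $\Sigma$ be a finite set of points. Then the finite quotients of $N$ whose composition factors lie in $\Sigma$ have bounded length.
\end{proposition}

\begin{proof}
Choose $F$ so that $N$ and the members of $\Sigma$ are defined over it. Put $N_{0}=N$, and let $N_{i+1}$ be the common kernel of all maps from $N_{i}$ to members of $\Sigma$. Each $N_{i}$ is cofinite in $N$ and is defined over $F$.

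A quotient of length $l$ with composition factors in $\Sigma$ is a quotient of $N/N_{l}$. So it suffices to show that the chain stabilizes. Suppose it does not, and put $Q(i,j)=N_{i}/N_{j}$ for $i<j$. These objects are all non-zero.

{\it Step 1: for each $l$, the objects $Q(i,j)$ with $j-i\leq l$ fall into finitely many isomorphism classes.} The object $Q(i,i+1)$ is a direct sum of members of $\Sigma$. Its length is bounded, by Proposition \ref{prop.bound} applied to each $E\in\Sigma$. So the objects in question have bounded multiplicity. They are defined over $F$, and Lemma \ref{lem.bounded} applies.

{\it Step 2: $\dim\End Q(i,j)$ is bounded.} The classes $[N_{i}]$ lie in the subgroup $\Lambda'\subset\Lambda_{1}$ generated by $N$ and $\Sigma$. This group is finitely generated. So by Proposition \ref{prop.bound}, only finitely many functionals on $\Lambda'$ have the form $\chi(-,N_{j})$. By the same proposition, each of them is bounded on the classes $[N_{i}]$.

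Hence $\chi(N_{i},N_{j})$ is bounded. By \eqref{eq.hom}, so is $\ext^{1}(N_{i},N_{j})$. The assertion follows from
$$\dim\End Q(i,j)\leq\hom(N_{i},Q(i,j))\leq\hom(N_{i},N_{i})+\ext^{1}(N_{i},N_{j}).$$

{\it Step 3: $\dim\End Q(i,j)$ is unbounded.} We show that for each $r$ there is an $l_{r}$ such that every interval of length $l_{r}$ in $\mathbb{N}$ contains $i<j$ with $\dim\End Q(i,j)\geq r$. We may take $l_{1}=1$.

Given $l_{r}$, let $s$ be the number of isomorphism classes in Step 1 for $l=l_{r}$, and put $l_{r+1}=(s+1)l_{r}$. Divide an interval of this length into $s+1$ intervals of length $l_{r}$. By the pigeonhole principle, it contains $i<j\leq i'<j'$ with
$$Q(i,j)\cong Q(i',j'),\qquad\dim\End Q(i,j)\geq r.$$
Now $Q(i,j)$ is a proper quotient of $Q(i,j')$, and $Q(i',j')$ is a subobject of it. So $\Hom(Q(i,j),Q(i',j'))$ embeds in $\End Q(i,j')$ as a space of non-invertible maps. This space does not contain the identity. Hence $\dim\End Q(i,j')\geq r+1$.

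Steps 2 and 3 contradict each other.
\end{proof}

\section{Finiteness over the centre}

\begin{theorem}\label{thm.finite}
Let $X$ be a smooth surface over $\Fbar$. If the Euler form is not symmetric, or if some $\PP_{\mu}$ is infinite, then $D$ is finite over its centre.
\end{theorem}

\begin{proof}
Suppose $D$ is not finite over its centre. We contradict Proposition \ref{prop.zimin} in each of two cases.

{\it Case 1: every $\PP_{\mu}$ is finite.} Then the Euler form is not symmetric, and all curves are ordinary by Corollary \ref{cor.special}.

If $\omega$ acted trivially on $\Lambda_{1}$, Serre duality would give $\chi(\kappa,\alpha)=\chi(\alpha,\kappa)$ for all $\kappa\in\Lambda_{1}$ and $\alpha\in\Lambda$. By Lemma \ref{lem.basic}(4), the Euler form would be symmetric. So there is an irreducible curve $N$ with $[N\omega]\neq[N]$.

By Theorem \ref{thm.chain}, $N$ has finite quotients of unbounded length whose composition factors lie in a single $\PP_{\mu}$. This contradicts Proposition \ref{prop.zimin}.

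{\it Case 2: some $\PP_{\mu}$ is infinite.} By Corollary \ref{cor.special}, Proposition \ref{prop.pencil} and Lemma \ref{lem.pi}, there is a point $q$ such that the points $q_{j}=q\omega^{j}$ satisfy $\chi(q_{i},q_{j})=0$ for all $i$ and $j$. By Corollary \ref{cor.through}, there is an ordinary curve $N_{0}=W_{a}$ with a surjection $N_{0}\to q_{0}$.

We construct inductively surjections $N_{j}\to q_{j}$, where $N_{j+1}$ is the kernel of the $j$th map. Given the $j$th map, consider the exact sequence
$$\Ext^{1}(N_{j+1},q_{j+1})\to\Ext^{2}(q_{j},q_{j+1})\to\Ext^{2}(N_{j},q_{j+1})=0.$$
The middle term is dual to $\End(q_{j+1})$, so the first term is non-zero. On the other hand,
$$\chi(N_{j+1},q_{j+1})=\chi(W_{a},q_{j+1})-\sum_{i=0}^{j}\chi(q_{i},q_{j+1})=0,$$
and $\Ext^{2}(N_{j+1},q_{j+1})=0$. So $\Hom(N_{j+1},q_{j+1})\neq0$, and the construction continues.

By Corollary \ref{cor.steps}, the points $q_{j}$ with $j\geq0$ have bounded multiplicity. They are all defined over one finite field. So by Lemma \ref{lem.bounded} they form a finite set $\Sigma$. The quotients $N_{0}/N_{j}$ now contradict Proposition \ref{prop.zimin}.
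\end{proof}

\chapter{Surfaces with Trivial Canonical Bimodule}

In this chapter $k$ has characteristic zero and $\omega$ is isomorphic to the identity functor. Our aim is the following result.

\begin{theorem}\label{thm.cy}
Under these hypotheses, $D$ is finite over its centre.
\end{theorem}

We first show that the Hilbert schemes we need are smooth. We then replace the Thom--Porteous formula by a formula of Markman.

\section{Smoothness of Hilbert schemes}

Put $R_{n}=k[t]/(t^{n+1})$. We use the $T^{1}$-lifting theorem of Ran and Kawamata \cite{Kaw,FM}. It says that a scheme in characteristic zero is smooth at a point if the following holds for every $R_{n}$-valued point centred there: each first order deformation of its restriction to $R_{n-1}$ lifts to a first order deformation over $R_{n}$.

\begin{lemma}\label{lem.smooth}
Let $\End(M)=k$, and let $E\to M$ be as in Section \ref{sec.families}. Then $\Hilb(E)$ is smooth at $M$.
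\end{lemma}

\begin{proof}
Let $R=R_{n}$, and let $E\otimes R\to M_{R}$ be a flat deformation of the quotient, with kernel $L_{R}$. Write $\Ext_{R}$ for Ext in the category of objects with an $R$-action.

If $G$ is $R$-flat and $tG'=0$, then $\Ext_{R}^{i}(G,G')=\Ext^{i}(G/tG,G')$. Filtering the second argument, we see that $\Ext^{3}_{R}(G,-)=0$ for flat $G$ and that $\Hom_{R}(M_{R},M_{R})=R$. We also see that the alternating sum of the dimensions of the spaces $\Ext^{i}_{R}(M_{R},M_{R})$ is $(n+1)\chi(M,M)$.

There is an exact sequence of flat objects
$$0\to M_{R}\to M_{R}\otimes_{k}R\xrightarrow{\,t\otimes1-1\otimes t\,}M_{R}\otimes_{k}R\to M_{R}\to0.$$
It shows that $\Ext^{2}_{R}(M_{R},M_{R})$ is the cokernel of the commutator with $t$ on $\Ext^{2}(M_{R},M_{R})$. Since $\omega$ is the identity, the dual of this cokernel is the kernel of the commutator with $t$ on $\End(M_{R})$. That kernel is $\Hom_{R}(M_{R},M_{R})=R$.

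Hence $\Ext^{1}_{R}(M_{R},M_{R})$ has dimension $(n+1)\ext^{1}(M,M)$. The sequence \eqref{eq.tangent} over $R$ now gives
$$\dim_{k}\Hom_{R}(L_{R},M_{R})=(n+1)\hom(L,M).$$
This is the space of first order deformations of our $R$-point. The kernel of its restriction map to $R_{n-1}$ is $\Hom(L,M)$. Comparing dimensions shows that the restriction map is onto.
\end{proof}

\section{The proof of Theorem \ref{thm.cy}}

\begin{lemma}[{\cite[Lemma 4]{Mar}}]\label{lem.markman}
Let $V^{0}\to V^{1}\to V^{2}$ be a complex of vector bundles on a smooth variety, whose first map is injective as a map of sheaves. Suppose the cokernel of the second map and the cokernel of the dual of the first are line bundles on a smooth subvariety $\Delta$ of even codimension $d\geq2$. If $V^{1}-V^{0}-V^{2}$ has rank $d-2$, then $c_{d}(V^{1}-V^{0}-V^{2})=[\Delta]$.
\end{lemma}

Since $D$ embeds in the function field of $A\otimes K$, we may assume that $k$ is uncountable. Suppose $D$ is not finite over its centre.

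{\it Step 1: there is no special curve.} Otherwise Proposition \ref{prop.pencil} and Lemma \ref{lem.pi} give a point $p$ with $\chi(p,p)=0$, so that $\ext^{1}(p,p)=2$. Put $\mu=e(p)$. By Lemma \ref{lem.smooth}, $\Hilb(\OO)$ is smooth of dimension $\mu+1$ at a surjection $\OO\to p$.

Let $\{p_{u}\}$ be the universal quotient on a small neighbourhood. The non-zero maps $\OO\to p_{u}$ which are not surjective form, up to scalars, a scheme projective over this neighbourhood. So after shrinking it, every $p_{u}$ is a point.

By Corollary \ref{cor.through}, $p$ is a quotient of an ordinary curve $W_{a}$, with $a\in A_{m}$. Multiplication by $a$ gives a map $H^{0}(p_{u})\to H^{0}(p_{u}(m))$ of vector bundles of rank $\mu$, whose kernel at $u$ is $\Hom(W_{a},p_{u})$. Its determinant vanishes at $p$, hence on a set of dimension at least $\mu$. Each isomorphism class occupies a set of dimension at most $\mu-1$. So $W_{a}$ has infinitely many point quotients, contrary to Corollary \ref{cor.few}.

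{\it Step 2: every irreducible curve $N$ has a point quotient.} By Step 1, $N$ is ordinary. By Lemmas \ref{lem.constant} and \ref{lem.smooth}, the constructions of Section \ref{sec.complete} apply to it, with $d=c+2$. Take $S$ smooth and $g$ \'etale. We claim that $P(N)>0$. This is clear if $d=0$, so assume $d>0$.

Choose a general $u\in U$. By Lemma \ref{lem.general} and Serre duality, the spaces $\Hom(N_{u},M_{s})$ and $\Ext^{2}(N_{u},M_{s})$ have dimension one for $s\in Z_{u}$ and vanish otherwise. By \eqref{eq.tangent}, $Z_{u}\cap S^{\circ}$ has dimension $f$, and its tangent space at a general point is the kernel of the Kodaira--Spencer map.

Let $S'$ be the intersection of $f$ general members of $|h|$. It is smooth of dimension $d$. It misses $Z_{u}\setminus S^{\circ}$ and meets $Z_{u}$ transversally in a non-empty finite set $\Delta$. At each $s\in\Delta$, the Kodaira--Spencer map $T_{s}S'\to\Ext^{1}(N_{u},N_{u})$ is an isomorphism.

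Near such a point, the restriction of the complex \eqref{eq.V} to $S'$ is the direct sum of a split exact complex and a complex
$$\OO_{S'}\to\OO_{S'}^{d}\to\OO_{S'}$$
whose maps vanish at $s$. Their linear parts are given, up to sign, by the Yoneda product with the Kodaira--Spencer class. By Serre duality, the Yoneda product on $\Ext^{1}(N_{u},N_{u})$ is a perfect pairing. So the entries of each map generate the maximal ideal of $s$. The composite of the two maps is zero, so the pairing is alternating and $d$ is even.

Lemma \ref{lem.markman} now shows that $P(N)=P(N_{u})$ is the number of points of $\Delta$. This proves the claim. By Corollary \ref{cor.maps}, there is a non-zero map $M_{s}(n)\to N\omega\cong N$ with $n<0$. Its cokernel is finite and non-zero, so $N$ has a point quotient.

{\it Step 3: conclusion.} By Step 1 and Corollary \ref{cor.special}, every $\PP_{\mu}$ is finite. By Lemma \ref{lem.nopoints}, some $W_{a}$ has no point quotient. But $W_{a}$ has an irreducible curve as a quotient, and this contradicts Step 2. \qed

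\backmatter

\begin{thebibliography}{ATV2}

\bibitem[Art]{Art} M. Artin, Some problems on three-dimensional graded domains, in {\it Representation theory and algebraic geometry}, London Math. Soc. Lecture Note Ser. 238, 1997, 1--19.

\bibitem[AS]{AS} M. Artin and J. T. Stafford, Semiprime graded algebras of dimension two, {\it J. Algebra} 227 (2000), 68--123.

\bibitem[ATV1]{ATV1} M. Artin, J. Tate and M. Van den Bergh, Some algebras associated to automorphisms of elliptic curves, in {\it The Grothendieck Festschrift}, vol. I, Birkh\"auser, 1990, 33--85.

\bibitem[ATV2]{ATV2} M. Artin, J. Tate and M. Van den Bergh, Modules over regular algebras of dimension 3, {\it Invent. Math.} 106 (1991), 335--388.

\bibitem[AZ1]{AZ1} M. Artin and J. J. Zhang, Noncommutative projective schemes, {\it Adv. Math.} 109 (1994), 228--287.

\bibitem[AZ2]{AZ2} M. Artin and J. J. Zhang, Abstract Hilbert schemes, {\it Algebr. Represent. Theory} 4 (2001), 305--394.

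\bibitem[Bea]{Bea} A. Beauville, Sur la cohomologie de certains espaces de modules de fibr\'es vectoriels, in {\it Geometry and analysis (Bombay, 1992)}, Tata Institute, 1995, 37--40.

\bibitem[Bel]{Bel} J. P. Bell, Filtered deformations of commutative algebras of Krull dimension two, arXiv:2312.05149.

\bibitem[Cha]{Cha} D. Chan, Twisted rings and moduli stacks of ``fat'' point modules in non-commutative projective geometry, arXiv:1010.5316.

\bibitem[CN]{CN} D. Chan and A. Nyman, Non-commutative Mori contractions and $\mathbb{P}^{1}$-bundles, arXiv:0904.1717.

\bibitem[ES]{ES} G. Ellingsrud and S. A. Str{\o}mme, Towards the Chow ring of the Hilbert scheme of $\mathbb{P}^{2}$, {\it J. Reine Angew. Math.} 441 (1993), 33--44.

\bibitem[FM]{FM} B. Fantechi and M. Manetti, On the $T^{1}$-lifting theorem, {\it J. Algebraic Geom.} 8 (1999), 31--39.

\bibitem[Ful]{Ful} W. Fulton, {\it Intersection theory}, second edition, Springer, 1998.

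\bibitem[GS]{GS} K. R. Goodearl and J. T. Stafford, The graded version of Goldie's theorem, {\it Contemp. Math.} 259 (2000), 237--240.

\bibitem[Kaw]{Kaw} Y. Kawamata, Unobstructed deformations. A remark on a paper of Z. Ran, {\it J. Algebraic Geom.} 1 (1992), 183--190.

\bibitem[Mar]{Mar} E. Markman, Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces, {\it J. Reine Angew. Math.} 544 (2002), 61--82.

\bibitem[Nym]{Nym} A. Nyman, Points on quantum projectivizations, arXiv:math/0210085.

\bibitem[Rai1]{Rai} E. M. Rains, The birational geometry of noncommutative surfaces, arXiv:1907.11301.

\bibitem[Rai2]{Rai2} E. M. Rains, The (noncommutative) geometry of difference equations, arXiv:2504.16187.

\bibitem[SV]{SV} S. P. Smith and M. Van den Bergh, Noncommutative quadric surfaces, {\it J. Noncommut. Geom.} 7 (2013), 817--856.

\bibitem[Sta]{Sta} J. T. Stafford, Noncommutative projective geometry, in {\it Proceedings of the ICM (Beijing, 2002)}, arXiv:math/0304210.

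\bibitem[Tab]{Tab} G. Tabuada, Noncommutative motives in positive characteristic and their applications, arXiv:1707.04248.

\bibitem[Vam]{Vam} P. V\'amos, On the minimal prime ideals of a tensor product of two fields, {\it Math. Proc. Cambridge Philos. Soc.} 84 (1978), 25--35.

\bibitem[VdB]{VdB} M. Van den Bergh, Existence theorems for dualizing complexes over non-commutative graded and filtered rings, {\it J. Algebra} 195 (1997), 662--679.

\bibitem[Zim]{Zim} A. I. Zimin, Blocking sets of terms, {\it Mat. Sb.} 119 (1982), 363--375.

\end{thebibliography}

\end{document}
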